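\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Limits on Recovering the Sparsest Element in an Arbitrary Subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose a subspace of $\R^n$ contains a sparse vector. We ask whether an efficient algorithm can find an element that is even roughly sparse. For random subspaces, known scaling laws say when this is possible. We prove that it is not possible for arbitrary subspaces. Under the Gap Exponential Time Hypothesis, every polynomial time algorithm fails, for some $\delta>0$, to distinguish subspaces that contain a vector with $n^{1-\delta}$ nonzeros from subspaces in which every vector has nearly the $\ell_1/\ell_2$ ratio of a Gaussian vector or a larger one. In this sense, nothing improves on returning a random element of the subspace. Under the ordinary Exponential Time Hypothesis, a similar statement holds for approximately sparse vectors, and every sparsity proxy $\ell_p/\ell_q$ with $1\le p\le 2\le q<\infty$ and $p<q$ is hard to approximate within $n^{1/(\log\log n)^{C}}$. This includes the $2\to4$ norm. Finally, approximating the $\ell_1/\ell_2$ proxy within any constant factor is NP-hard under randomized reductions.
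\end{abstract}

\section{Introduction}

Let $W\subset\R^n$ be a $k$-dimensional subspace, specified by a basis. The sparsest element problem is
\begin{align}
\min\|z\|_0 \text{ such that } z\in W,\ z\neq0. \label{l0}
\end{align}
It is NP-hard \cite{CP}, even to approximate within a constant factor \cite{BGLR}. These results say little about what algorithms are used for in practice. A vector with many tiny entries is dense according to \eqref{l0}, yet it is a perfectly good answer in most applications. Algorithms therefore optimize a ratio of norms. Writing $\|z\|_{L_p}=n^{-1/p}\|z\|_p$, the relevant quantities are
\begin{align}
\Delta_{p,q}(W)=\max_{z\in W,\ z\ne0}\frac{\|z\|_{L_q}}{\|z\|_{L_p}},\qquad p<q. \label{proxy}
\end{align}
If $W$ contains a vector with $s$ nonzeros, then $\Delta_{p,q}(W)\ge (n/s)^{1/p-1/q}$. This paper studies whether such a vector helps an algorithm find any element with a large ratio.

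\subsection{Applications}

The quantities \eqref{proxy} arise in at least three settings.
\begin{itemize}
\item Dictionary learning and sparse principal component analysis. Some approaches to both problems call a routine that finds a sparse element of a subspace \cite{SWW,DH}. A routine that worked for every subspace would free that step from assumptions on the data.
\item Certifying a sensing matrix. Basis pursuit with a matrix $M$ recovers all signals with fewer than $n/(4\Delta^2)$ nonzeros, where $\Delta=\Delta_{1,2}(\ker M)$ \cite{KT}. If instead $\ker M$ contains an $s$-sparse vector, no decoder recovers all $s$-sparse signals. One would like to tell these cases apart.
\item Hypercontractivity. The number $\Delta_{2,q}(W)$ is the $2\to q$ norm of the projector onto $W$. It is closely tied to small-set expansion and to quantum separability \cite{BBHKSZ}.
\end{itemize}

\subsection{What $n$ Linear Programs Achieve}

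Spielman, Wang, and Wright \cite{SWW} proposed to solve, for each $1\le i\le n$,
\begin{align}
\min\|z\|_1 \text{ such that } z\in W,\ z(i)=1. \label{lp}
\end{align}
Demanet and Hand \cite{DH} showed that one of these programs returns an $s$-sparse vector planted among $k$ Gaussian vectors when $s\lesssim n/\sqrt{k\log n}$. For random subspaces, methods based on fourth moments later reached larger sparsities \cite{BKS,HSSS}, up to $n^{3/2}/k$ apart from logarithms \cite{MW}.

The programs \eqref{lp} retain some power without randomness. Suppose $W$ contains an $s$-sparse vector whose largest entry is at $i$, and let $\Pi$ be the projector onto $W$. The $i$th output has $\|z\|_1\le s$ and $\|z\|_2\ge \Pi_{ii}^{-1/2}$. Hence $\|z\|_1\ll\sqrt n\|z\|_2$ whenever $s\ll\sqrt n$. If $\Pi_{ii}\lesssim k/n$, the same holds whenever $s\ll n/\sqrt k$. The programs also compute $\Delta_{1,\infty}$ exactly, and their convex analogues compute $\Delta_{p,\infty}$.

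For larger $s$, the baseline is a standard Gaussian vector $z$ in $W$. It has $\E\|z\|_1\le\sqrt{2/\pi}\sqrt{nk}$, and $\|z\|_2$ concentrates near $\sqrt k$. Thus for large $k$ the ratio $\|z\|_{L_1}/\|z\|_{L_2}\le\sqrt{2/\pi}+o(1)$ comes for free. We call $W$ \emph{$\eta$-spread} if nothing in it does noticeably better:
\begin{align}
\|z\|_1\ge\bigl(\sqrt{2/\pi}-\eta\bigr)\sqrt n\,\|z\|_2\quad\text{for all } z\in W. \label{spread}
\end{align}

\subsection{Complexity Hypotheses} \label{sec:hyp}

All algorithms and reductions below are randomized, with bounded error. Every reduction starts from the following problem, in which $B$ and $\alpha>0$ are constants.
\begin{align}
\text{Given}&: \text{a 3-CNF formula on $N$ variables, each occurring at most $B$ times} \notag\\
\text{YES}&: \text{some assignment satisfies every clause} \label{gapsat}\\
\text{NO}&: \text{every assignment violates at least $\alpha N$ clauses} \notag
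\end{align}
For suitable $B$ and $\alpha$, we use three standard levels of hardness.
\begin{itemize}
\item Problem \eqref{gapsat} is NP-hard, by the PCP theorem and degree reduction \cite{D07,PY}.
\item The Exponential Time Hypothesis (ETH) says that 3SAT needs exponential time. By sparsification \cite{IPZ} and nearly linear PCPs \cite{D07}, it implies that \eqref{gapsat} cannot be solved in time $2^{N/\log^aN}$, for a universal constant $a$.
\item Gap-ETH \cite{D16,MR} says that \eqref{gapsat} cannot be solved in time $O(2^{\gamma N})$, for some $\gamma>0$.
\end{itemize}

\subsection{Exactly Sparse Vectors}

Our main theorem says that a sparse vector cannot be detected even when the alternative is as spread as a subspace of large dimension can be.

\begin{theorem} \label{thm-exact}
Assume Gap-ETH. For every $C$ there is a $\delta>0$ such that, for every $\eta>0$, no algorithm running in time $n^C$ distinguishes between the following cases:
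\begin{enumerate}[(a)]
\item $W$ contains a nonzero vector $v$ with $\|v\|_0\le n^{1-\delta}$;
\item $W$ is $\eta$-spread.
\end{enumerate}
\end{theorem}

An algorithm that found a vector violating \eqref{spread} in case (a) would distinguish the cases. So even when $W$ contains a vector with a polynomially small fraction of nonzeros, one cannot efficiently improve on a Gaussian element of $W$. In particular, no polynomial time algorithm approximates $\Delta_{p,2}$ within $n^{o(1)}$, for any $1\le p<2$.

Since $k\le n$, the theorem also limits scaling laws. The programs \eqref{lp} beat the baseline for $s\ll n/\sqrt k$ when $\Pi_{ii}\lesssim k/n$. No polynomial time algorithm does so for all subspaces at $s\le n/k^{o(1)}$.

\subsection{Approximately Sparse Vectors and Other Proxies}

If the hidden vector may have a small tail, the ordinary ETH suffices. Let $v_s$ denote the best $s$-sparse approximation of $v$.

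\begin{theorem} \label{thm-approx}
Assume ETH. There is a universal constant $C$ such that the following hold with $\delta_n=n^{-1/(\log\log n)^C}$.
\begin{enumerate}[(i)]
\item For every $\eta>0$, no polynomial time algorithm distinguishes $\eta$-spread subspaces from subspaces that contain a nonzero $v$ with $\|v-v_s\|_2\le\delta_n\|v\|_2$, where $s=\lfloor\delta_nn\rfloor$.
\item For fixed $1\le p\le2\le q<\infty$ with $p<q$, no polynomial time algorithm approximates $\Delta_{p,q}$ within a factor $1/\delta_n$.
\end{enumerate}
\end{theorem}

Part (ii) gives a dichotomy. Among the proxies $\ell_p/\ell_q$ with $1\le p\le 2\le q\le\infty$ and $p<q$, those with $q=\infty$ are optimized exactly by $n$ convex programs. All the others are hard to approximate within an almost polynomial factor.

\subsection{NP-Hardness of the $\ell_1/\ell_2$ Proxy}

For the $\ell_1/\ell_2$ ratio, a separate argument needs no exponential time hypothesis.

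\begin{theorem} \label{thm-np}
Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial time algorithm approximates $\Delta_{1,2}$ within any constant factor.
\end{theorem}

\subsection{Discussion}

The closest earlier work is by Bhattiprolu \cite{Bha}. He shows that $\Delta_{1,2}$ cannot be approximated within $2^{\log^{1-\eps}n}$ unless NP has randomized quasipolynomial time algorithms. His basic reduction has a gap of $1+1/\mathrm{polylog}(n)$, so a constant factor already requires superpolynomial size. Theorem \ref{thm-np} removes this loss. His result covers only $p$ tending to $1$, and he leaves fixed $p\in(1,2)$ open. Theorems \ref{thm-exact} and \ref{thm-approx} cover every such $p$, with larger factors but under stronger hypotheses.

Barak et al.\ \cite{BBHKSZ} proved under ETH that $\Delta_{2,4}$ is hard to approximate within about $2^{\sqrt{\log n}}$. Theorem \ref{thm-approx}(ii) raises this to $n^{1/(\log\log n)^C}$ under the same hypothesis, and it applies to every real $q>2$. Gaps between nearly sparse and well spread subspaces follow from the Small-Set Expansion Hypothesis \cite{BBHKSZ}. To our knowledge, they had not been derived from ETH or Gap-ETH. For exponents on the same side of $2$, see \cite{BGGLT}.

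Several of our ideas come from earlier work. Storing many bits of an assignment in a short unit vector, and testing a tensor product of such vectors, comes from quantum proof systems with unentangled provers \cite{ABDFS,BT,CD,HM}. Manurangsi \cite{Man} obtained factors of the same almost polynomial form for densest subgraph. Conditioning on one tensor factor at a time is the usual way to show that such norms are multiplicative; see, for example, \cite{King}. Our proof chooses the next factor adaptively, and gains at a constant fraction of the steps. In Theorem \ref{thm-np}, testing a vector at all scales is due to Bhattiprolu \cite{Bha}. We take a maximum over the scales where he takes an average. To do so we use Kashin's theorem, much as it is used in connection with Grothendieck's theorem \cite{Pis}.

Some questions remain open. We do not prove hardness for one fixed exponent $\delta$ against all polynomial time algorithms. In particular, we do not show that $n/\sqrt k$ is the exact worst-case threshold. We obtain NP-hardness only for $\Delta_{1,2}$. Finally, our hard instances are not Gaussian subspaces, so the results say nothing about the planted-random model of \cite{DH}.

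\subsection{Notation}

A \emph{state} on a Euclidean space $\cH$ is a positive semidefinite operator of trace one. A random vector $\xi$ is \emph{isotropic} on $\cH$ if $\E\ip{\xi}{x}^2=\|x\|^2$ for all $x\in\cH$. An unmarked norm is Euclidean. For a tensor $x\in\cH^{\otimes S}$, an index $j\in S$, and a vector $y$, let $x\cdot_jy$ be the contraction of the $j$th factor of $x$ with $y$. If $\|x\|=1$, its \emph{marginal} at $j$ is the state $\sigma_j$ defined by $\ip{y}{\sigma_jy}=\|x\cdot_jy\|^2$. Logarithms are natural.

\section{Proofs}

Theorems \ref{thm-exact} and \ref{thm-approx} share one reduction. We encode each group of $b$ variables as a unit vector in a space of dimension $2^{o(b)}$, and we take the tensor product over the groups. The clauses become linear constraints on this product. The encodings are chosen to be the sparsest vectors in their space. If the formula is far from satisfiable, the constraints force many tensor factors away from the encodings, and each such factor loses some sparsity.

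\subsection{From a Formula to a Subspace} \label{sec:tensor}

A \emph{gadget} for $b$ bits consists of a Euclidean space $\cH$, an isotropic random vector $\xi$, unit vectors $\psi_f\in\cH$ for $f\in\{\pm1\}^b$, and linear functionals $\ell_0,\dots,\ell_b$ such that
\begin{align}
\ell_0(\psi_f)\ne0\quad\text{and}\quad \ell_i(\psi_f)=f_i\,\ell_0(\psi_f)\quad\text{for } 1\le i\le b. \label{readout}
\end{align}
We call the $\psi_f$ \emph{codewords}.

Take a formula as in \eqref{gapsat}, with $+1$ meaning true. Divide its variables into $\lceil N/b\rceil$ groups of size $b$, adding unused variables if necessary. Give each group $g$ three \emph{sites} $(g,1),(g,2),(g,3)$, so that there are $D=3\lceil N/b\rceil$ sites. Each site carries a copy of $\cH$. We impose two kinds of constraints.
\begin{itemize}
\item For the $i$th variable of group $g$ and for $t\in\{2,3\}$, take the functional $\ell_i\otimes\ell_0-\ell_0\otimes\ell_i$ on the sites $(g,1)$ and $(g,t)$.
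\item For each clause, suppose its $t$th literal is $s_t\in\{\pm1\}$ times variable $i_t$ of group $g_t$. Take the functional $\bigotimes_{t=1}^3(\ell_0-s_t\ell_{i_t})$ on the sites $(g_1,1),(g_2,2),(g_3,3)$.
\end{itemize}
By \eqref{readout}, the first kind vanishes on a product of codewords exactly when the two copies of the variable agree. The second kind vanishes exactly when the clause is satisfied.

For a set $S$ of sites, let $\cL_S\subset\cH^{\otimes S}$ consist of the tensors whose contraction with every constraint lying inside $S$ is the zero tensor. Let $\cL$ be this space when $S$ contains all the sites. Two facts are immediate. In the YES case, $\cL$ contains a product of $D$ codewords. Also,
\begin{align}
x\in\cL_S\ \Longrightarrow\ x\cdot_jy\in\cL_{S\setminus\{j\}}\quad\text{for all } j\in S \text{ and all } y. \label{closed}
\end{align}
If $\cL=\{0\}$, the formula is unsatisfiable and the reduction stops, so we assume otherwise.

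Choose $\kappa\in(0,1]$ so that $w(\Psi)^2\ge\kappa\|w\|^2$ whenever $w$ is a constraint, $\Psi$ is a product of codewords on its sites, and $w(\Psi)\ne0$. Call a state $\sigma$ \emph{far} if $\ip{\psi_f}{\sigma\psi_f}\le1-\kappa/4$ for all $f$. Set $\tau=\lfloor\alpha N/(bB)\rfloor$. When $N/b$ is large, $\tau\ge c_0D$ with $c_0=\alpha/(6B)$.

\begin{lemma} \label{lem-far}
In the NO case, if $S$ omits fewer than $\tau$ sites, then every unit vector $x\in\cL_S$ has a far marginal.
\end{lemma}

\begin{proof}
Suppose not. Then each $j\in S$ has a codeword whose projector $\Pi_j$, acting on site $j$, satisfies $\|(I-\Pi_j)x\|^2<\kappa/4$. Let $w$ be a constraint inside $S$. Let $\Psi$ be the product of the chosen codewords on its sites, and let $\Pi$ be the product of the corresponding projectors. There are at most three of these, and they commute, so $\|\Pi x\|^2>1-3\kappa/4$.

On the other hand, $x$ lies in the tensor product of $\ker w$ with the remaining sites. Hence $\|\Pi x\|^2\le1-w(\Psi)^2/\|w\|^2$. By the choice of $\kappa$, we must have $w(\Psi)=0$.

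The chosen codewords therefore agree on each group with no omitted site, and they satisfy every clause that involves only such groups. Fewer than $\tau bB\le\alpha N$ clauses involve another group. This contradicts the NO case.
\end{proof}

Let $\Xi=\xi_1\otimes\cdots\otimes\xi_D$, with independent copies of $\xi$. It is isotropic on $\cH^{\otimes D}$. For a state $\sigma$, write $F_r(\sigma)=\E\ip{\xi}{\sigma\xi}^{r/2}$. The next lemma is the core of the reduction.

\begin{lemma} \label{lem-tensor}
Suppose $F_r(\sigma)\le M$ for all states and $F_r(\sigma)\le M'$ for all far states. In the NO case,
\begin{align}
\E|\ip{\Xi}{x}|^r\le M^{D-\tau}(M')^{\tau}\|x\|^r\quad\text{for all } x\in\cL. \label{tensor-bound}
\end{align}
The same statement holds with all three inequalities reversed.
\end{lemma}

\begin{proof}
Set $A_D=1$. Set $A_t=MA_{t+1}$ for $\tau\le t<D$, and $A_t=M'A_{t+1}$ for $t<\tau$. Write $\Xi_S$ for the product of the $\xi_j$ over $S$. We show by downward induction on $t$ that $\E|\ip{\Xi_S}{x}|^r\le A_t\|x\|^r$ whenever $S$ omits $t$ sites and $x\in\cL_S$. This is trivial for $t=D$.

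Let $t<D$ and $\|x\|=1$. Pick $j\in S$. If $t<\tau$, use Lemma \ref{lem-far} to pick it so that $\sigma_j$ is far. Condition on $\xi_j$ and apply \eqref{closed} with the induction hypothesis:
\begin{align*}
\E|\ip{\Xi_S}{x}|^r=\E|\ip{\Xi_{S\setminus\{j\}}}{x\cdot_j\xi_j}|^r\le A_{t+1}\,\E\|x\cdot_j\xi_j\|^r=A_{t+1}F_r(\sigma_j)\le A_t.
\end{align*}
The case $t=0$ is \eqref{tensor-bound}. The reversed statement has the same proof.
\end{proof}

Lemma \ref{lem-tensor} makes the NO case less sparse than the YES case. To make it fully spread, we add up independent copies. For an integer $R\ge1$, let
\begin{align}
\zeta=R^{-1/2}\sum_{j=1}^R\varepsilon_j\Xi_j, \label{zeta}
\end{align}
where the $\Xi_j$ are independent copies of $\Xi$ and the $\varepsilon_j$ are independent random signs. This vector is again isotropic.

\begin{lemma} \label{lem-sum}
Let $\|x\|=1$ and $0<\eps\le1/2$. Write $Z=\ip{\Xi}{x}$ and $Y=\ip{\zeta}{x}$. Then
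\begin{align}
\P(Y\ne0)\le R\,\P(Z\ne0)\quad\text{and}\quad \E|Y|^{2-2\eps}\le R^\eps\,\E|Z|^{2-2\eps}. \label{sum-yes}
\end{align}
Moreover, for every $\eta>0$ there is a $\beta_0>0$, depending only on $\eta$, such that $R^{-\eps}\E|Z|^{2+2\eps}\le\beta_0$ implies $\E|Y|\ge\sqrt{2/\pi}-\eta/2$.
\end{lemma}

\begin{proof}
The first bound is a union bound. For the second, average over the signs: for $r\le2$,
\[
\E_\varepsilon\Bigl|\sum_j\varepsilon_jZ_j\Bigr|^r\le\Bigl(\sum_jZ_j^2\Bigr)^{r/2}\le\sum_j|Z_j|^r.
\]
For the last claim, put $\beta=R^{-\eps}\E|Z|^{2+2\eps}$. For $0<t\le1$ we have $\E Z^21_{|Z|>t\sqrt R}\le\beta t^{-2\eps}\le\beta/t$. Along any sequence of examples with $\beta\to0$, Lindeberg's condition therefore holds, and $Y$ converges in distribution to $N(0,1)$. Since $\E Y^2=1$, it follows that $\E|Y|\to\sqrt{2/\pi}$.
\end{proof}

Finally, we pass to a subspace of $\R^n$ by sampling. Let $\zeta_1,\dots,\zeta_n$ be independent copies of $\zeta$, and define
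\begin{align}
Ax=(\ip{\zeta_i}{x})_{i=1}^n,\qquad W=A\cL. \label{defW}
\end{align}

\begin{lemma} \label{lem-sample}
Fix $q\ge2$. Suppose $\dim\cL\le K$ and $\|\zeta\|\le K$ always, and let $n=\lceil K^{2q+8}\rceil$. For each $r\in[1,q]$, with probability $1-o(1)$ as $K\to\infty$,
\[
\|Ax\|_{L_r}^r=(1+o(1))\,\E|\ip{\zeta}{x}|^r\quad\text{uniformly over } x\in\cL.
\]
\end{lemma}

\begin{proof}
Let $x$ be a unit vector. By Hoeffding's inequality, $\|Ax\|_{L_r}^r$ differs from its mean by more than $K^{-3}$ with probability at most $2e^{-2K^2}$. Take a union bound over a $K^{-q-3}$-net of the sphere, which has at most $(3K^{q+3})^K$ points. Both the quantity and its mean are $qK^q$-Lipschitz on the unit ball, so they differ by $O(K^{-3})$ on the whole sphere. The mean is at least $1/K$, because $\E\ip{\zeta}{x}^2=1$ and $|\ip{\zeta}{x}|\le K$.
\end{proof}

Taking $r=2$ shows in particular that $A$ is injective on $\cL$ with high probability.

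\subsection{Proof of Theorem \ref{thm-exact}}

We need codewords that are exactly sparse, and that no other vector can beat. The uncertainty principle supplies them. For a vector $x$ on a finite abelian group $\Gamma$, let $\hat x$ be its unitary Fourier transform. For unit $x$, let $H(x)$ be the Shannon entropy of the distribution $|x|^2$. We use the following known result \cite{OP}.

\begin{lemma} \label{lem-up}
Every unit vector $x$ on $\Gamma$ satisfies $H(x)+H(\hat x)\ge\log|\Gamma|$. Equality holds exactly when $x$ is a constant times a character times the indicator of a coset of a subgroup.
\end{lemma}

Fix an integer $m$. Let $G=\F_2^m\times\F_2^m$ and $\Gamma=G\times G$, so that $|\Gamma|=2^{4m}$. Identify $f\in\{\pm1\}^{m^2}$ with the matrix $T\in\F_2^{m\times m}$ given by $f_{ij}=(-1)^{T_{ij}}$. Let $V_f=\{(u,Tu):u\in\F_2^m\}\subset G$, and define
\[
\psi_f=2^{-m}1_{V_f\times V_f},\qquad \cH=\mathrm{span}\{\psi_f\}\subset\R^\Gamma.
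\]
The functionals $\ell_0(x)=x(0)$ and $\ell_{ij}(x)=\sum_y(-1)^{y_i}x((e_j,y),0)$ satisfy \eqref{readout}, with $b=m^2$.

With probability $1/2$, let $\xi$ be $2^{2m}$ times a random coordinate vector of $\R^\Gamma$. Otherwise let $\xi$ be a random character. Then $\ip{\xi}{x}$ is $|\Gamma|^{1/2}$ times a random entry of $x$ or of $\hat x$, so $\xi$ is isotropic. Both $\psi_f$ and $\hat\psi_f$ have $2^{2m}$ nonzeros. Hence
\begin{align}
\P(\ip{\xi}{\psi_f}\ne0)=\rho,\quad\text{where }\rho=2^{-2m}. \label{rho}
\end{align}

\begin{lemma} \label{lem-gadget1}
Let $\sigma$ be a state on $\cH$, and let $X=\ip{\xi}{\sigma\xi}$. Then $\E X\log X\le\log(1/\rho)$. There is a $\theta=\theta(m)>0$ such that $\E X\log X\le\log(1/\rho)-\theta$ whenever $\sigma$ is far.
\end{lemma}

\begin{proof}
First let $\sigma=xx^t$. Then $\E X\log X=\log|\Gamma|-(H(x)+H(\hat x))/2$, which is at most $\log(1/\rho)$ by Lemma \ref{lem-up}. Suppose equality holds. Then $x$ is a constant times a character on a coset $C$, and it vanishes elsewhere.

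Every element of $\cH$ is invariant under $(g,g')\mapsto(g',g)$ and $(g,g')\mapsto(g,g+g')$. So if $(g,g')\in C$, then $x$ takes the same value at $(g,g')$, $(g',g+g')$, and $(g+g',g)$. These three points sum to $0$. In characteristic two, a coset contains the sum of any three of its points, and the sign of $x$ at the sum is the product of the three signs. Hence $0\in C$ and $x(g,g')=x(0)$. Thus $C$ is a subgroup and $x$ is constant on it.

The subgroup $C$ contains $(g,g')+(g,g+g')=(0,g)$, and by symmetry it contains $(g,0)$, $(0,g')$, and $(g',0)$. It follows that $C=V\times V$ for a subspace $V\subset G$. Every element of $\cH$ satisfies $\sum_\gamma x(\gamma)=2^{2m}x(0)$, which gives $|V|=2^m$. Every element of $\cH$ also vanishes at $((0,y),0)$ for $y\ne0$. So $V$ is the graph of a matrix, and $x=\pm\psi_f$ for some $f$.

A general state is a convex combination of states $xx^t$, so the inequality follows from the convexity of $t\log t$. If equality holds, it holds for every $x$ that appears in such a combination. Every unit vector in the range of $\sigma$ appears in one, and only finitely many unit vectors give equality. Hence $\sigma=\psi_f\psi_f^t$, which is not far. The far states form a compact set, so $\theta$ exists.
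\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exact}]
Treat $m$ as a constant, to be chosen last. Since $0\le X\le|\Gamma|$, Taylor's theorem gives a constant $C_m$ such that $X^{1+\eps}\le X+\eps X\log X+C_m\eps^2$ for $0<\eps\le1$. Also $\E X=1$. By Lemma \ref{lem-gadget1}, we may apply Lemma \ref{lem-tensor} with $r=2+2\eps$,
\[
M=\rho^{-\eps}e^{C_m\eps^2},\quad\text{and}\quad M'=Me^{-\eps\theta}.
\]
Choose $\eps=\min(1/2,\,c_0\theta/(2C_m))$ and $\theta'=\min(c_0\theta/4,\,\log(1/\rho))$. In the NO case, every unit vector $x\in\cL$ then satisfies
\[
\E|\ip{\Xi}{x}|^{2+2\eps}\le\rho^{-\eps D}e^{-2\eps\theta'D}.
\]
Take $R=\lceil\rho^{-D}e^{-\theta'D}\rceil$ in \eqref{zeta}. Define $W$ by \eqref{defW}, using Lemma \ref{lem-sample} with $q=2$ and $K=|\Gamma|^D$. This is allowed because $\|\zeta\|\le\sqrt R\,|\Gamma|^{D/2}\le K$. It gives $n=2^{48mD}$.

In the NO case, $R^{-\eps}\E|\ip{\Xi}{x}|^{2+2\eps}\le e^{-\eps\theta'D}$, which tends to $0$. By Lemmas \ref{lem-sum} and \ref{lem-sample}, $W$ is $\eta$-spread with probability $1-o(1)$.

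In the YES case, let $x\in\cL$ be a product of codewords. By \eqref{rho} and \eqref{sum-yes},
\[
\P(\ip{\zeta}{x}\ne0)\le R\rho^D\le2e^{-\theta'D}.
\]
By Markov's inequality, with probability $1-o(1)$ the nonzero vector $Ax$ has at most $e^{-\theta'D/2}n$ nonzeros. This number equals $n^{1-\delta}$ for a constant $\delta=\delta(m)>0$.

The space $\cL$ is rational and $\sqrt R\,\zeta$ has integer entries. So an exact basis of $W$ can be computed in time $n^{O(1)}$, with an exponent independent of $m$. Since $D=3\lceil N/m^2\rceil$, we have $n=2^{O(N/m)}$. An algorithm with running time $n^C$ would therefore solve \eqref{gapsat} in time $2^{O((C+1)N/m)}$. For large enough $m$, this contradicts Gap-ETH.
\end{proof}

\subsection{Proof of Theorem \ref{thm-approx}}

Under ETH the groups must have polylogarithmic size, so compactness no longer suffices. We use a second gadget, whose moments can be computed exactly for all exponents.

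Let $d=b+1$ and $\cH=\R^d$. Let $\psi_f=(1,f)/\sqrt d$, and let $\ell_0,\dots,\ell_b$ be the coordinates. A constraint that does not vanish on a product of codewords $\Psi$ has $w(\Psi)^2/\|w\|^2$ equal to $2/d^2$ or $8/d^3$. So we may take $\kappa=d^{-3}$. Define the harmonic polynomial
\[
h(x)=\sum_ix_i^4-\frac{3}{d+2}\|x\|^4.
\]
On the unit sphere, $h$ has mean zero and $-2/d\le h\le1$. Let $\xi=\sqrt d\,\omega$, where $\omega$ has density $1-h$ with respect to the uniform probability measure on the sphere. Write $\mu_r=\E|\ip{\xi}{\psi_f}|^r$.

\begin{lemma} \label{lem-gadget2}
The vector $\xi$ is isotropic, and $\mu_r$ does not depend on $f$. There is a universal $c>0$ such that the following holds for $r\ge1$ and $d\ge r+3$.
\begin{itemize}
\item If $r\ge2$, then $F_r(\sigma)\le\mu_r$ for all states, and $F_r(\sigma)\le\mu_re^{-c(r-2)d^{-7}}$ for far states.
\item If $r\le2$, then both inequalities are reversed.
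\end{itemize}
\end{lemma}

\begin{proof}
We first compute the moments for a unit vector $x$; this is a case of the Funk--Hecke formula. Let $g\sim N(0,I_d)$. By the mean value property,
\[
\E\, h(g)e^{t\ip{g}{x}-t^2/2}=\E\, h(g+tx)=t^4h(x).
\]
Hence the conditional mean of $h(g)$ given $\ip{g}{x}=u$ is $h(x)(u^4-6u^2+3)$. It follows that $\E\, h(g)|\ip{g}{x}|^r=r(r-2)h(x)\E|g_1|^r$. In polar coordinates, using $\E\|g\|^{r+4}=(d+r)(d+r+2)\E\|g\|^r$, this becomes
\begin{align}
\E|\ip{\xi}{x}|^r=m_r\bigl(1-\lambda_rh(x)\bigr),\qquad\lambda_r=\frac{r(r-2)}{(d+r)(d+r+2)}. \label{funk}
\end{align}
Here $m_r$ is the value of the left side when $\omega$ is uniform. Taking $r=2$ shows that $\xi$ is isotropic.

For unit $x$, we have $h(x)=h(\psi_f)+e(x)$, where $e(x)=\sum_i(x_i^2-1/d)^2$. So \eqref{funk} can be written as $\mu_r(1-\lambda_r'e(x))$, where $\lambda_r'$ has the sign of $r-2$ and $|\lambda'_r|\ge|r-2|/(8d^2)$.

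Now let $\sigma$ be a state. Draw $y\sim N(0,\sigma)$ and set $\bar y=y/\|y\|$. Then $\sigma=\E\|y\|^2\bar y\bar y^t$, and the weights $\|y\|^2$ have mean one. Put $\bar e=\E\|y\|^2e(\bar y)$. Jensen's inequality gives $F_r(\sigma)\le\mu_r(1-\lambda_r'\bar e)$ for $r\ge2$, and the reverse for $r\le2$. It remains to show that $\bar e\ge d^{-5}/20$ when $\sigma$ is far.

Choose an index $o$ with $\sigma_{oo}\ge1/d$. For $i\ne o$, put $a_i^\pm=\E(y_i\pm y_o)^2$. The larger of these two numbers is at least $1/d$. So there is a sign $s_i$ with $\E(y_i-s_iy_o)^2\le d\,a_i^+a_i^-$. Centered jointly Gaussian variables satisfy $\E|UV|\ge(2/\pi)(\E U^2\,\E V^2)^{1/2}$. Therefore
\[
a_i^+a_i^-\le\frac{\pi^2}{4}\bigl(\E|y_i^2-y_o^2|\bigr)^2\le\frac{\pi^2}{4}\,\E\|y\|^2(\bar y_i^2-\bar y_o^2)^2\le5\bar e.
\]
Set $s_o=1$. Then $s/\sqrt d=\pm\psi_f$ for some $f$. The quantity $1-\ip{\psi_f}{\sigma\psi_f}$ is the mean squared distance from $y$ to the line through $s$, so
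\[
1-\ip{\psi_f}{\sigma\psi_f}\le\E\|y-y_os\|^2\le5d^2\bar e.
\]
For a far state the left side is at least $d^{-3}/4$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-approx}]
Take $b=\lceil\log^{a+1}N\rceil$, with $a$ as in Section \ref{sec:hyp}. In both parts we will have $n=d^{\Theta(D)}$. Thus $\log n=o(N/\log^aN)$, and a polynomial time algorithm for either problem would contradict ETH. Also $\log\log n\sim\log N$, so $d$ is bounded by a fixed power of $\log\log n$. It therefore suffices to produce gaps of the form $e^{\Omega(D/d^{14})}$.

In the YES case, a product of codewords $x\in\cL$ has $\E|\ip{\Xi}{x}|^r=\mu_r^D$ for every $r$. In the NO case, Lemmas \ref{lem-tensor} and \ref{lem-gadget2} show that every unit vector $x\in\cL$ satisfies
\begin{align}
\E|\ip{\Xi}{x}|^r\le\mu_r^D\,e^{-c_1(r-2)d^{-7}D}\quad\text{for } r\ge2, \label{no-moments}
\end{align}
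where $c_1=cc_0$. The reverse inequality holds for $1\le r\le2$.

For part (ii), take $R=1$ and $K=d^D$ in Lemma \ref{lem-sample}. Let $\Delta^*=(\mu_q^{1/q}/\mu_p^{1/p})^D$. In the YES case, $\Delta_{p,q}(W)\ge(1-o(1))\Delta^*$. In the NO case, applying \eqref{no-moments} at $q$ and its reverse at $p$ gives
\[
\Delta_{p,q}(W)\le(1+o(1))\,\Delta^*\exp\bigl(-2c_1(1/p-1/q)\,d^{-7}D\bigr).
\]
This proves (ii).

For part (i), we compare moments just above and just below $2$. Let $\phi(r)=\log\mu_r$, which is convex with $\phi(2)=0$. The variable $Z=\ip{\xi}{\psi_f}$ has $\E Z^2=1$ and $\E Z^4\le6$. Hence $\phi''(r)\le\mu_r^{-1}\E|Z|^r\log^2|Z|$ is bounded by a universal constant on $[1,3]$. Writing $\mu_\pm=\mu_{2\pm2\eps}$, we get a universal $C_1$ with
\[
\mu_+\mu_-\le e^{C_1\eps^2}\quad\text{for }0<\eps\le1/2.
\]
Choose $\eps=2c_1d^{-7}/(C_1+2)$, and put $\beta=e^{-\eps^2D}$. Then \eqref{no-moments} gives, in the NO case,
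\begin{align}
\E|\ip{\Xi}{x}|^{2+2\eps}\le\mu_+^De^{-(C_1+2)\eps^2D}\le\beta^2\mu_-^{-D}. \label{no-close}
\end{align}

By \eqref{funk}, $\mu_1\to\sqrt{2/\pi}$ as $d\to\infty$. Convexity then gives $\phi(2-2\eps)\le2\eps\phi(1)\le-\eps^2$ for large $d$, so $\beta\mu_-^{-D}\ge1$. We may thus pick an integer $R$ with
\[
\beta\mu_-^{-D}\le R^\eps\le2\beta\mu_-^{-D}.
\]
Since $Z^2\le d$, we have $\mu_-\ge d^{-\eps}$, and so $R\le2^{1/\eps}d^D$. Define $W$ by \eqref{defW}, using Lemma \ref{lem-sample} with $q=2$ and $K=d^{2D}$.

In the NO case, \eqref{no-close} gives $R^{-\eps}\E|\ip{\Xi}{x}|^{2+2\eps}\le\beta$, which tends to $0$. So $W$ is $\eta$-spread with high probability, by Lemmas \ref{lem-sum} and \ref{lem-sample}.

In the YES case, \eqref{sum-yes} gives $\E|\ip{\zeta}{x}|^{2-2\eps}\le2\beta$. With high probability, $v=Ax$ then satisfies $\|v\|_2^2\ge3n/4$ and $\sum_i|v_i|^{2-2\eps}\le3\beta n$. At most $3\beta n$ entries of $v$ exceed $1$ in magnitude, and the squares of the other entries sum to at most $3\beta n$. Hence $\|v-v_s\|_2\le2\sqrt\beta\,\|v\|_2$ for $s\ge\lfloor3\beta n\rfloor$. Since $\beta=e^{-\Omega(D/d^{14})}$, this proves (i).

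In both parts, the reduction outputs the matrix of $A$ in an orthonormal basis of $\cL$, computed to entrywise accuracy $n^{-10}$. This takes time $n^{O(1)}$, using rejection sampling for $\omega$. All the norms of $Ax$ used above are at least $\|x\|/(2K)$, so the rounding changes them by factors of $1+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-np}}

Here we represent an assignment directly by a vector $x\in\R^N$. The difficulty is that $x$ can gain Euclidean length cheaply through a few very large entries. We penalize such entries with a maximal function, which needs the maximum of $O(\log N)$ Euclidean norms. The following lemma lets us express that maximum by an $\ell_1$ norm of polynomial size.

\begin{lemma} \label{lem-kashin}
There is a universal $C_0$ with the following property. In randomized polynomial time one can produce rational $N\times U$ matrices $P$ and $Q$, with $U=O(N)$, such that with probability $1-o(1)$:
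\begin{enumerate}[(i)]
\item every $z\in\ker Q$ satisfies $\|Pz\|_2\le C_0\|z\|_{L_1}$;
\item every $y\in\R^N$ equals $Pz$ for some $z\in\ker Q$ with $\|z\|_\infty\le\|y\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a large constant multiple of $N$, and let $P_0$ and $Q$ be independent $N\times U$ random sign matrices. With probability $1-o(1)$, three standard facts hold with universal constants $c$ and $C$, where we may take $c$ rational:
\begin{itemize}
\item $\|P_0\|\le C\sqrt U$;
\item $\|z\|_{L_2}\le C\|z\|_{L_1}$ for all $z\in\ker Q$ \cite{Kas};
\item $\|P_0^ty+Q^ty'\|_{L_1}\ge c\|(y,y')\|_2$ for all $y,y'$ \cite{Sch}.
\end{itemize}
Set $P=P_0/(cU)$. The first two facts give (i). The third bounds from below the support function of the image of $[-1,1]^U$ under $z\mapsto U^{-1}(P_0z,Qz)$. This image therefore contains the ball of radius $c$, and in particular it contains $(cy,0)$ for every unit vector $y$. That is (ii).
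\end{proof}

Add unused variables so that $N=4^h$, which changes $\alpha$ by at most a factor of $4$. An \emph{interval} is a subset of $\{1,\dots,N\}$ of the form $\{t4^j+1,\dots,(t+1)4^j\}$, with $0\le j\le h$. Let $x_I$ be the vector $x$ with its entries outside $I$ set to zero. Consider the linear space of tuples $(x_0,x,(z_I))$, with one $z_I\in\R^U$ for each interval, such that
\[
Qz_I=0\quad\text{and}\quad Pz_I=|I|^{-1/2}x_I.
\]
For a clause $c$ whose literals have the values $y_1,y_2,y_3\in\{\pm x_i\}$, put $\lambda_c=(x_0-y_1-y_2-y_3)/2$. When $x_0=1$ and $x\in\{\pm1\}^N$, we have $|\lambda_c|\le1$ if the clause is satisfied, and $\lambda_c=2$ if it is not. With all averages uniform, define
\begin{gather*}
T_1=\E_i\max(|x_0|,|x_i|),\qquad T_2=\E_c\max(|x_0|,|\lambda_c|),\\
T_3=\E_{i,u}\max\Bigl(|x_0|,\,\max_{I\ni i}|z_I(u)|\Bigr),\qquad \cN=\frac{T_1+T_2+T_3}{3}.
\end{gather*}
Each $T_j$ is at least $|x_0|$. By Lemma \ref{lem-kashin}(ii), a satisfying assignment extends to a tuple with $x_0=1$ and $\cN=1$. By Lemma \ref{lem-kashin}(i) and convexity, every tuple satisfies
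\begin{align}
T_3\ge\E_i\max\bigl(|x_0|,\,x^*(i)/C_0\bigr),\quad\text{where } x^*(i)=\max_{I\ni i}|I|^{-1/2}\|x_I\|_2. \label{maximal}
\end{align}
In particular, $\|x\|_{L_2}\le C_0T_3\le3C_0\cN$.

\begin{lemma} \label{lem-round}
There is a constant $\eta>0$ such that, in the NO case, $x_0=1$ and $\cN\le1+\eta$ imply $\|x\|_{L_2}^2\le1-\eta$.
\end{lemma}

\begin{proof}
Each $T_j$ is at most $1+3\eta$. Let $\Lambda=2C_0$, so that $\|x\|_{L_2}\le\Lambda$ when $\eta\le1/3$. By \eqref{maximal}, the set $\Omega=\{i:x^*(i)>\Lambda\}$ has at most $3\eta N$ elements.

We now use the stopping time argument of Stein \cite{Ste}. The set $\Omega$ is a disjoint union of maximal intervals on which the mean of $x_i^2$ exceeds $\Lambda^2$. None of them is the whole index set. Each therefore has a parent on which the mean is at most $\Lambda^2$, so its own mean is at most $4\Lambda^2$. Hence $\E_ix_i^21_\Omega(i)\le12\Lambda^2\eta$.

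Outside $\Omega$ we have $|x_i|\le\Lambda$, so $(x_i^2-1)_+\le(\Lambda+1)(|x_i|-1)_+$. Moreover $\E_i(|x_i|-1)_+=T_1-1\le3\eta$. Altogether, $\E_i(x_i^2-1)_+=O(\eta)$.

Suppose that $\|x\|_{L_2}^2>1-\eta$. Then $\E_i|x_i^2-1|=O(\eta)$. So the nearest sign vector $f$ satisfies $\|x-f\|_1=O(\eta N)$. The assignment $f$ violates at least $\alpha N$ clauses. Replacing $f$ by $x$ changes the values $\lambda_c$ by a total of at most $B\|x-f\|_1$. There are at most $BN$ clauses, so $T_2\ge1+\alpha/(2B)$ when $\eta$ is small. For small enough $\eta$, this contradicts $T_2\le1+3\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-np}]
Let $\cQ=(1-\beta)x_0^2+\beta\|x\|_{L_2}^2$, where $\beta>0$ is a small constant such that $\sqrt\beta$ and $\sqrt{1-\beta}$ are rational. In the YES case, some tuple has $\cQ=\cN=1$. We claim that in the NO case every tuple satisfies
\begin{align}
\cQ\le(1-\beta\eta)\,\cN^2. \label{gapQ}
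\end{align}
Normalize so that $\cN=1$, which gives $|x_0|\le1$. If $|x_0|\ge1/(1+\eta)$, then Lemma \ref{lem-round} applies after rescaling and yields $\|x\|_{L_2}^2\le(1-\eta)x_0^2$. This implies \eqref{gapQ}. Otherwise $\cQ\le(1+\eta)^{-2}+9C_0^2\beta$, which implies \eqref{gapQ} when $\beta$ is small enough.

Next we write $\cN$ as an $\ell_1$ norm. It is a sum of polynomially many terms $\|y\|_\infty$, where each $y\in\R^t$ is a linear function of the tuple and $t\le h+2$. For each term, introduce variables $w_s$ for $s\in\{\pm1\}^t$, subject to $\sum_sw_ss=y$. There are at most $4\sqrt N$ such variables per term, and the least possible value of $\sum_s|w_s|$ is $\|y\|_\infty$.

Let $W_0$ be the subspace of all vectors $w$ that arise in this way from some tuple. Each $w$ determines $x_0$ and $x$ linearly, so $\cQ=\|Sw\|_2^2$ for a rational linear map $S$ into $\R^{N+1}$. In the YES case, some $w\in W_0$ has $\|Sw\|_2=\|w\|_1=1$. In the NO case, $\|Sw\|_2\le\sqrt{1-\beta\eta}\,\|w\|_1$ on all of $W_0$.

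Now let $W$ consist of the vectors
\[
z=\bigl(N^{-1}Sw,\ N^{-3}w,\dots,N^{-3}w\bigr),\qquad w\in W_0,
\]
where $w$ is repeated $N^3$ times. Then
\begin{gather*}
\|w\|_1\le\|z\|_1\le\|w\|_1+2N^{-1/2}\|Sw\|_2,\\
\|Sw\|_2\le N\|z\|_2\le\|Sw\|_2+N^{-1/2}\|w\|_1.
\end{gather*}
So the maximum of $N\|z\|_2/\|z\|_1$ over $W$ is at least $1-o(1)$ in the YES case, and at most $\sqrt{1-\beta\eta}+o(1)$ in the NO case. This is a constant gap for $\Delta_{1,2}$.

Finally, $\Delta_{1,2}$ is multiplicative under tensor products. Indeed, suppose $\|z\|_2\le\nu\|z\|_1$ on $W$ and $\|z\|_2\le\nu'\|z\|_1$ on $W'$. For a matrix $Z\in W\otimes W'$, Minkowski's inequality gives
\[
\|Z\|_2\le\nu\Bigl(\sum_j\|Z_{:,j}\|_1^2\Bigr)^{1/2}\le\nu\sum_i\|Z_{i,:}\|_2\le\nu\nu'\|Z\|_1,
\]
where $\|Z\|_1$ and $\|Z\|_2$ are entrywise norms. Products of maximizers attain this bound. A constant tensor power of $W$ therefore gives any desired constant gap, in polynomial time.
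\end{proof}

\end{document}
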